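# The Koszul complex of a semidirect product and finitely presented abelian-by-polycyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finitely generated extensions of an abelian $p$-group $A$ by a polycyclic group $Q$ are finitely presented. This happens precisely when $Q$ acts on $A$ through a group which is virtually nilpotent of class at most two, and the degree two term $\bigwedge^2(A/pA)$ of the Koszul complex is a finitely generated $Q$-module. The proof extends the Bieri–Strebel invariant from characters to coadjoint orbits. For $Q$ of class two it also gives a sufficient condition for finite presentability with arbitrary abelian $A$.

## 1. Introduction

Let $G$ be a finitely generated group with an abelian normal subgroup $A$ such that $Q=G/A$ is polycyclic. By the work of Hall [H], $A$ is a noetherian $\mathbb ZQ$-module. It is an old problem to decide, in terms of this module, whether $G$ is finitely presented. For abelian $Q$ it was solved in 1980 by Bieri and Strebel [BS]: a certain set of characters of $Q$ attached to $A$ must contain no antipodal pair.

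For non-abelian $Q$ the known conditions are either necessary or sufficient. Robinson and Strebel [RS] found finitely presented examples which are not virtually nilpotent-by-abelian. Brookes, Roseblade and Wilson [BRW] and Brookes [Br] showed that, if $G$ is finitely presented, then its quotient by the Fitting subgroup is virtually nilpotent of class at most two. Groves and Strebel [GS] showed that every finitely generated group of class two occurs as such a quotient. Strebel [St] gave a sufficient condition in terms of a central series of $Q$. To our knowledge no criterion was available, even for $A$ of prime exponent and $Q$ of class two. The analogous problem for Lie algebras was solved by Bryant and Groves [BG2].

Our criterion has a parallel in the approach of Greenstein and Mazorchuk [GM] to the semidirect product of a bialgebra with a Koszul algebra. They keep the bialgebra as the base, although it is not semisimple, and study the product through the terms of the Koszul complex, on which the bialgebra acts by its comultiplication. For the bialgebra $\mathbb F_pQ$, the analogous statement is that the relations of $G$ are counted by the $Q$-module $\bigwedge^2(A/pA)$. Since group algebras are not graded, this does not follow from [GM] and needs a separate proof.

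In the present paper we solve the problem when $A$ is a $p$-group. We prove (Theorem 4.5) that **$G$ is finitely presented if and only if $Q/C_Q(A)$ is virtually nilpotent of class at most two and $\bigwedge^2(A/pA)$ is a finitely generated $\mathbb F_pQ$-module**. In particular, the answer does not depend on the extension class. The link between the two sides is an invariant of modules over groups of class two, which is a union of coadjoint orbits. Absence of antipodal orbits implies finite presentability for every abelian $A$ (Proposition 4.3). We prove the converse only for $p$-groups, so the problem for arbitrary $A$ is not settled here (see §5.3).

Section 2 contains preliminaries. In Section 3 we define the invariant and relate it to the exterior square. In Section 4 we construct finite presentations and prove the main theorem. Section 5 contains examples.

## 2. Generalities

**2.1.** Throughout, $p$ is a prime and $k=\mathbb F_p$. Modules are left modules, and ${}^gx=gxg^{-1}$. We use two results of [H]. If $Q$ is polycyclic-by-finite, then $\mathbb ZQ$ is noetherian, and every finitely generated extension of an abelian group by $Q$ satisfies the maximal condition on normal subgroups.

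**2.2.** Let $M$ be a $kQ$-module. The Koszul complex of the semidirect product of $kQ$ with $S(M)$ has terms $S(M)\otimes\bigwedge^iM$, with $Q$ acting diagonally (cf. [GM, §§2.5, 3.2]). For groups, the following well-known trace of this complex survives.

**Lemma.** *Let $A$ be an abelian normal subgroup of $G$ with $Q=G/A$ polycyclic-by-finite. If $G$ is of type $FP_2$ over $k$, then $\bigwedge^2(A/pA)$ is a finitely generated $kQ$-module.*

*Proof.* Apply $k\otimes_{kA}-$ to a free $kG$-resolution of $k$ which is finitely generated in degrees at most two. Since $kQ$ is noetherian, $H_2(A,k)$ is a noetherian $kQ$-module. It contains $H_2(A,\mathbb Z)\otimes k\cong\bigwedge^2(A/pA)$. ∎

**2.3.** Let $B$ be a finitely generated module over a group $N$. Fix a finitely generated subgroup $B_0$ which generates $B$ as a module. For $\Omega\subset N$ put $B_\Omega=\sum_{n\in\Omega}nB_0$. A *rule* is a finite set $L\subset N$ with $B_0\subset B_L$.

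For a non-zero character $\chi:N\to\mathbb R$ the following are equivalent (cf. [BS]):

1. $\chi$ is positive on some rule;
2. $B=B_{\{\chi\ge c\}}$ for all $c\in\mathbb R$;
3. $B=B_{\{\chi\ge0\}}$.

Indeed, (2) follows from (1) by iterating the rule, and (1) follows from (3) by translation. By (2), these conditions do not depend on $B_0$. We write $\chi\in\Sigma(B)$ if they hold.

**2.4.** In the rest of this section $B\neq0$ is a finitely generated $kN$-module, and $\pi:N\to\mathbb Z^d$ is an epimorphism whose kernel $K$ is central and finitely generated. We only consider characters which factor through $\pi$.

The next statement belongs to the circle of polyhedrality theorems of Bieri and Groves [BG1], studied for crossed products by Brookes, Groves and Wadsley. Our proof is the Gröbner fan argument of [MR], with the compactness argument of [Si].

**Proposition.** *There is a finite family of rules such that every $\chi\in\Sigma(B)$ is positive on one of them.*

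*Proof.* The module $E=kN\otimes_kB_0$ is graded by $\mathbb Z^d$. Let $I$ be the kernel of $E\to B$. By an order we mean a translation invariant total order $\prec$ on $\mathbb Z^d$. For $0\ne f\in E$, let $\operatorname{in}_\prec f$ be the non-zero component of least degree. Let $\operatorname{in}_\chi f$ be the sum of the non-zero components on whose degrees $\chi$ is least.

Put $\Delta_j=\{a\in\mathbb Z_{\ge0}^d:\sum a_i\le j\}$, and let $I_j$ consist of the elements of $I$ with all degrees in $\Delta_j$. The ring $S=\bigoplus_jk[\pi^{-1}\Delta_j]h^j$, with $h$ a central variable, is an iterated skew polynomial ring over $kK$, hence noetherian. For a fixed order, the elements $(\operatorname{in}_\prec f)h^j$ with $f\in I_j$ span an $S$-submodule of $S\otimes B_0$. So there is a finite set $\mathcal G$ of elements $g\in I_{j(g)}$ such that every non-zero $f\in I_j$ satisfies

$$\operatorname{in}_\prec f=\sum_{g\in\mathcal G}r_g\operatorname{in}_\prec g.\tag{2.1}$$

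Here each non-zero $r_g\in kN$ is homogeneous, $\deg r_g\in\Delta_{j-j(g)}$, and $\deg r_g+\deg\operatorname{in}_\prec g=\deg\operatorname{in}_\prec f$. The *division step* $f\mapsto f-\sum r_gg$ preserves $I_j$ and raises the initial degree. As $\Delta_j$ is finite, it can be repeated only finitely often.

Let $\prec'$ be an order with $\operatorname{in}_{\prec'}g=\operatorname{in}_\prec g$ for all $g\in\mathcal G$. If $\operatorname{in}_\prec f\ne\operatorname{in}_{\prec'}f$, then a division step for $\prec$ only changes components which are $\prec'$-higher than $\operatorname{in}_{\prec'}f$. After finitely many steps the two initial terms coincide. Hence (2.1) holds for $\prec'$ with the same $\mathcal G$. The orders form a closed subset of the compact space $\{\pm\}^{\mathbb Z^d\setminus0}$, so a single finite set $\mathcal G$ works for all orders.

Now let $\chi\in\Sigma(B)$. Every element of $I$ has a translate in some $I_j$. Dividing with respect to an order which refines $\chi$, we get $\operatorname{in}_\chi f\in\sum_gkN\operatorname{in}_\chi g$ for all non-zero $f\in I$. Since $\chi$ is positive on a rule, each $b$ in a basis of $B_0$ can therefore be written as

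$$1\otimes b=\sum_gr_{b,g}\operatorname{in}_\chi g .$$

Let $D\subset\mathbb Z^d$ be generated by the differences of degrees occurring in one and the same $\operatorname{in}_\chi g$. We may choose the $r_{b,g}$ homogeneous modulo $D$, with each summand of degree $0$ modulo $D$.

Then $\sum_gr_{b,g}\,g\in I$ is the sum of $1\otimes b$ and further terms. These terms are positive for every character $\chi'$ such that $\operatorname{in}_{\chi'}g=\operatorname{in}_\chi g$ for all $g\in\mathcal G$. This gives one rule which serves all such $\chi'$. There are only finitely many possibilities for the family $(\operatorname{in}_\chi g)_{g\in\mathcal G}$. ∎

**2.5.** The use of a Minkowski sum in the next proof is borrowed from [GP].

**Lemma.** *Let $U$ be a linear space of characters, and suppose that $\chi+U\subset\Sigma(B)$. Let $\theta:N\to U^*$ be the evaluation map, and fix a norm on $U^*$. There is $\rho$ such that, for every $c$,*

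$$B_0\subset B_{\{n\,:\,|\theta(n)|\le\rho,\ \chi(n)\ge c\}}.$$

*Proof.* Let $L_1,\dots,L_r$ be the rules of Proposition 2.4. The function $u\mapsto\max_i\min_{L_i}(\chi+u)$ on $U$ is positive and affine on finitely many polyhedral pieces. So it exceeds some $\gamma>0$ everywhere. Put $\psi=(\theta,\chi):N\to U^*\oplus\mathbb R$ and $e=(0,1)$, and set

$$P_i=\operatorname{conv}\big(\{0\}\cup(\psi(L_i)-\gamma e)\big),\qquad P=P_1+\dots+P_r+\mathbb R_{\ge0}e.$$

We claim that for each $y\in P$ there is $i$ with $y+\psi(L_i)\subset P+\gamma e$. We may assume that $y$ is the lowest point of $P$ on the line $y+\mathbb Re$. Since $P$ is a polyhedron, some functional $\chi+u$ with $u\in U$ attains its minimum over $P$ at $y$. Thus $y=\sum y_j$, where $y_j$ minimizes $\chi+u$ over $P_j$. Choose $i$ with $\chi+u>\gamma$ on $L_i$. Then $y_i=0$, so $y+P_i\subset P$, which proves the claim.

As $0\in P$, induction on $j$ gives $B_0\subset B_{\psi^{-1}(P+j\gamma e)}$. The projection of $P$ to $U^*$ is bounded, and its projection to $\mathbb R$ is bounded below. ∎

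## 3. Tame modules

**3.1.** In this section $Q$ is a finitely generated torsion-free nilpotent group of class at most two. Let $Z$ be the preimage of the torsion subgroup of $Q/Q'$. It is central, and $V=Q/Z$ is free abelian. Choose $x_1,\dots,x_m\in Q$ lifting a basis of $V$, and a basis $z_1,\dots,z_n$ of $Z$.

In exponential coordinates, the real Malcev completion of $Q$ is $\mathfrak q=\mathfrak v\oplus\mathfrak z$ with

$$(x,t)(x',t')=(x+x',\,t+t'+\beta(x,x')),$$

where $\beta$ is bilinear and alternating. We declare the $x_i$ and the $z_j$ to be orthonormal bases of $\mathfrak v$ and $\mathfrak z$. We write $q=(\bar q,t(q))$ and regard $V$ as a lattice in $\mathfrak v$.

For $v\in\mathfrak z$ define a skew operator $J_v$ on $\mathfrak v$ by $\langle J_vx,y\rangle=\langle v,\beta(x,y)\rangle$. A pair $\xi=(u,v)\in\mathfrak v\oplus\mathfrak z$ defines the function $\xi(q)=\langle u,\bar q\rangle+\langle v,t(q)\rangle$, and

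$$\xi(qq')=\xi(q)+\xi(q')+\langle J_v\bar q,\bar q'\rangle.\tag{3.1}$$

The characters of $Q$ are the $\xi$ with $v=0$. The coadjoint orbit of $\xi$ is $(u+\operatorname{Im}J_v,v)$, and its stabilizer is $\ker J_v\oplus\mathfrak z$.

**3.2.** For $\xi=(u,v)\ne0$, $\lambda>0$ and $c\in\mathbb R$, put

$$\Pi_\xi(\lambda,c)=\{q\in Q:\ \xi(q)\ge\lambda|J_v\bar q|^2+c\}.$$

This is a paraboloid around the stabilizer of $\xi$. For a finitely generated $\mathbb ZQ$-module $A$, define

$$\Sigma_A=\{\xi\ne0:\ \Pi_\xi(\lambda,c)\text{ contains a rule for all }\lambda,c\}.$$

We call $A$ *tame* if, for every $\xi\ne0$, at least one of $\xi$ and $-\xi$ lies in $\Sigma_A$. The set $\Sigma_A$ is a union of coadjoint orbits, and its characters form the set $\Sigma(A)$ of §2.3. For abelian $Q$ this is therefore the notion of [BS].

**Lemma.**

(a) *We have $\xi\in\Sigma_A$ if and only if $A=A_{\Pi_\xi(\lambda,c)}$ for all $\lambda,c$. The set $\Sigma_A$ does not depend on $A_0$.*

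(b) *For a submodule $A'$ we have $\Sigma_{A'}\cap\Sigma_{A/A'}\subset\Sigma_A\subset\Sigma_{A/A'}$.*

(c) *If $A$ is finite, then $\Sigma_A$ contains every $\xi\neq0$. If $A$ is a $p$-group, then $\Sigma_A=\Sigma_{A/pA}$.*

*Proof.* Given $f,f'\in Q$ and $\lambda,c$, formula (3.1) yields $\lambda',c'$ with $f\,\Pi_\xi(\lambda',c')f'\subset\Pi_\xi(\lambda,c)$. This proves (a).

Part (b) follows from (a), by choosing $A_0$ to contain a generating subgroup of $A'$.

For finite $A$ take $A_0=A$ and note that the paraboloids are non-empty. If $A$ is a $p$-group, it has finite exponent, and each $p^iA/p^{i+1}A$ is a quotient of $A/pA$. Now apply (b). ∎

**3.3.** Suppose that one of $\pm u$ lies in $\Sigma_A$ for every non-zero character $u$. By compactness of the unit sphere, there are a finite family $\mathcal L_0$ of rules and $\gamma>0$ with the following property. To each unit vector $u\in\mathfrak v$ one can attach $\epsilon=\pm1$ and $L\in\mathcal L_0$ such that

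$$\epsilon\langle u,\bar s\rangle\le-\gamma\qquad(s\in L).\tag{3.2}$$

Let $\ell_0$ bound $|\bar s|$ for all these $s$, and put $R_0=\ell_0^2/\gamma$. If $|x|>R_0$ and $\big|u-x/|x|\big|\le\gamma/(2\ell_0)$, then

$$|x+\epsilon\bar s|^2\le|x|^2-\gamma|x|+\ell_0^2<|x|^2\qquad(s\in L).\tag{3.3}$$

**3.4.** The diagonal action of $Q$ on a tensor square extends to $Q\times Q$. We exploit this through the intermediate normal subgroup

$$N=\{(q,qz):q\in Q,\ z\in Z\}\subset Q\times Q.$$

**Proposition.** *Let $M$ be a finitely generated $kQ$-module such that $\bigwedge^2M$ is finitely generated. Then $M$ is tame.*

*Proof.* We may assume $M\ne0$. Take for $M_0$ a finite dimensional subspace $W$ which generates $M$ and is such that $\bigwedge^2W$ generates $\bigwedge^2M$.

*Step 1: characters.* Suppose that neither $u$ nor $-u$ lies in $\Sigma_M$, for some non-zero character $u$. There are non-zero linear forms $f_+$ and $f_-$ on $M$ which vanish on $M_{\{u\ge0\}}$ and $M_{\{u\le0\}}$, respectively. These two subspaces span $M$, so $f_+\wedge f_-\ne0$. But this form vanishes on $q\bigwedge^2W$ for every $q$, a contradiction.

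*Step 2: $B=M\otimes M$ is finitely generated over $N$.* By Step 1 we may use §3.3. Consider $q_1W\otimes q_2W$ with $x=\bar q_2-\bar q_1$ of length greater than $R_0$. Apply the rule attached to $x/|x|$ to the second factor if $\epsilon=1$, and to the first factor if $\epsilon=-1$. By (3.3) this decreases $|x|$.

Hence $B$ is spanned by the subspaces with $|x|\le R_0$, and these form finitely many $N$-orbits. After enlarging $W$, we may assume that $B_0=W\otimes W$ generates $B$ over $N$.

We apply §§2.4 and 2.5 to $\pi(q,qz)=(\bar q,z)$. The corresponding characters are

$$\chi_{u,v}(q,qz)=\langle u,\bar q\rangle+\langle v,t(z)\rangle .$$

Fix $v\ne0$ and put $\chi=\chi_{0,v}$.

*Step 3: $\chi\in\Sigma(B)$.* Otherwise there is a linear form $\Phi\ne0$ on $B$ which vanishes on $B_{\{\chi\ge0\}}$. The flip $\sigma$ of $B$ interchanges $B_{\{\chi\ge0\}}$ and $B_{\{\chi\le0\}}$. These subspaces span $B$, so $\Phi\ne\Phi\sigma$.

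Thus $\Phi-\Phi\sigma$ is a non-zero form on $\bigwedge^2M$. Since $\chi$ vanishes on the diagonal subgroup, this form vanishes on every $q\bigwedge^2W$. This is a contradiction.

*Step 4: $\chi_{u,v}\in\Sigma(B)$ for all $u\in\operatorname{Im}J_v$.* Let

$$\Theta=\{x\in\mathfrak v:\ \chi_{2J_vx,\,v}\notin\Sigma(B)\}.$$

For $g\in Q$, the element $(1,g)$ acts on $B$ and normalizes $N$, so it preserves $\Sigma(B)$. Conjugation by it transforms $\chi_{u,v}$ into $\chi_{u+2J_v\bar g,\,v}$. Hence $\Theta$ is invariant under translation by $V$.

By Proposition 2.4, membership in $\Theta$ is decided by the signs of finitely many affine functions. So the boundary of $\Theta$ lies in finitely many affine hyperplanes. This boundary is invariant under the lattice $V$, and must therefore be empty. Since $0\notin\Theta$ by Step 3, we get $\Theta=\varnothing$.

*Step 5: conclusion.* Let $\xi=(u,v)$, and suppose that neither $\xi$ nor $-\xi$ lies in $\Sigma_M$. Then there are $\lambda,c$ and linear forms $f_\pm$ on $M$ which vanish on $M_{\Pi_{\pm\xi}(\lambda,c)}$ but not on $W$.

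By Step 4 and Lemma 2.5, there is $\rho$ such that $W\otimes W$ lies in the span of the subspaces $qW\otimes qzW$ with

$$|J_v\bar q|\le\rho,\qquad\langle v,t(z)\rangle\ge2(\lambda\rho^2+c).$$

Since $\xi(qz)-\xi(q)=\langle v,t(z)\rangle$, each such pair satisfies $qz\in\Pi_\xi(\lambda,c)$ or $q\in\Pi_{-\xi}(\lambda,c)$. So $f_-\otimes f_+$ vanishes on $W\otimes W$, which is absurd. ∎

## 4. Finite presentability

**4.1.** In §§4.1–4.3, $Q$ is as in §3.1 and $A$ is a tame $\mathbb ZQ$-module, not necessarily a $p$-group. Rules are taken with respect to a fixed $A_0$. The following lemma supplies the quantity on which we shall induct.

**Lemma.** *There are a finite family of rules $\mathcal L\supset\mathcal L_0$, numbers $R\ge R_0$ and $T$, and a real function $F$ on the tube $\Omega=\{q\in Q:|\bar q|\le R\}$ such that:*

(a) *$F(q^{-1})=F(q)$, and $F(q)-|t(q)|$ is bounded;*

(b) *if $q\in\Omega$ and $|t(q)|\ge T$, then there are $q'\in\{q,q^{-1}\}$ and $L\in\mathcal L$ with $q's\in\Omega$ and $F(q's)<F(q)$ for all $s\in L$.*

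*Proof.* If $\mathfrak z=0$, take $F=0$ and $T=1$. Otherwise, for a unit vector $v\in\mathfrak z$, put $K_v=(-J_v^2)^{1/4}$. This operator is positive semidefinite, depends continuously on $v$, and has the same kernel as $J_v$. The polar decomposition of the normal operator $J_v$ gives

$$|\langle J_vx,y\rangle|\le|K_vx|\,|K_vy|.$$

Choose $\lambda>0$ with $\ell_0\|K_v\|\le\lambda\gamma$ for all unit $v$. For $g\in\mathfrak v$, $\epsilon=\pm1$ and $s=(y,\tau)\in Q$, put

$$E(g,v,\epsilon,s)=\epsilon\big(\langle g,y\rangle+\lang v,\tau\rangle\big)+\frac{|g|}{2\lambda}|K_vy|+\lambda\langle K_vy,y\rangle .$$

We claim that there are a finite family $\mathcal L\supset\mathcal L_0$ and $\eta>0$ such that every pair $(g,v)$ admits $\epsilon$ and $L\in\mathcal L$ with

$$E(g,v,\epsilon,s)\le-\eta(1+|g|)\qquad(s\in L).\tag{4.1}$$

For $|g|$ larger than a suitable $g_0$, we use the sign and the rule attached to $g/|g|$ in (3.2). They give $E\le-\gamma|g|/2+\mathrm{const}$.

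For $|g|\le g_0$, choose $\epsilon$ such that $-\epsilon(g,v)\in\Sigma_A$. For fixed $(g,v)$, the last two terms of $E$ are at most $C(1+|J_vy|^2)$ for some $C$. So there is a rule on which $E<0$. This is an open condition on $(g,v)$, and the claim follows by compactness.

Let $\ell_1$ bound $|\bar s|$ on the rules in $\mathcal L$. For a constant $\kappa>0$ put

$$\phi_v(x)=\lambda\langle K_vx,x\rangle+\kappa|x|^4,\qquad g=\nabla\phi_v(x)=2\lambda K_vx+4\kappa|x|^2x .$$

The two summands of $g$ have non-negative inner product. Hence $|g|\ge2\lambda|K_vx|$ and $|g|\ge4\kappa|x|^3$. The second inequality gives $\kappa|x|^2\le\kappa^{1/3}(1+|g|)$. We can therefore fix $\kappa$ so small that, for all $x$ and $v$,

$$6\kappa(|x|+\ell_1)^2\ell_1^2\le\tfrac\eta2(1+|g|).$$

Let $q=(x,t)$ with $t\neq0$, put $v=t/|t|$, and choose $\epsilon$ and $L$ for $(g,v)$ as above. For $s=(y,\tau)\in L$ put

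$$(x',t')=(x+\epsilon y,\ t+\epsilon\tau+\beta(x,y)).$$

This element is $qs$ if $\epsilon=1$, and $(q^{-1}s)^{-1}$ if $\epsilon=-1$. Taylor's formula and (4.1) give

$$\langle v,t'-t\rangle+\phi_v(x')-\phi_v(x)\le E(g,v,\epsilon,s)+6\kappa(|x|+|y|)^2|y|^2\le-\eta/2.\tag{4.2}$$

As $|x|\to\infty$, we have $|g|\to\infty$ and $g/|g|-x/|x|\to0$, uniformly in $v$. So by (3.3) we can choose $R\ge R_0$ such that $|x|>R-\ell_1$ implies $|x'|<|x|$. Then $|x|\le R$ always implies $|x'|\le R$.

Define $F(x,t)=|t|+\phi_{t/|t|}(x)$ for $t\ne0$, and $F(x,0)=0$. Part (a) is clear. On $\Omega$ the difference $t'-t$ is bounded, and $\phi_v(x)$ is uniformly continuous in $(v,x)$. Hence $F(x',t')-F(x,t)$ differs from the left side of (4.2) by $o(1)$ as $|t|\to\infty$. This proves (b). ∎

**4.2.** Let $G$ be any extension of $A$ by $Q$. As in [BS], we construct a finitely presented group which maps onto $G$ and force the commutation relations by induction.

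Lift the $x_i$ and $z_j$ to $G$. The $x_i^{\pm1}$ are the *horizontal* letters and the $z_j^{\pm1}$ the *vertical* letters. A *swap* interchanges subwords $\alpha$ and $\alpha'$, where $(\alpha,\alpha')$ is one of the following pairs:

- $(yz,zy)$, with $z$ vertical and $y$ arbitrary;
- $(xx',x'x\,c)$, with $x,x'$ horizontal and $c$ a fixed vertical word such that both sides agree in $Q$.

Let $X\subset A$ be a finite set which generates $A$ as a module and contains the values of all words $\alpha'\alpha^{-1}$ and $\alpha^{-1}\alpha'$. Apply Lemma 4.1 with $A_0=\langle X\rangle$. For each $s$ in a rule of $\mathcal L$, fix a word $\tilde s$ representing it.

Given an integer $\ell$, let $\tilde G$ be generated by the $x_i$, the $z_j$ and $X$, subject to the following finitely many relations, all of which hold in $G$.

1. The words $\alpha'\alpha^{-1}$ and $\alpha^{-1}\alpha'$ equal the corresponding elements of $X$.
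2. For $a,b\in X$ and words $r,r'$ of length at most $\ell$, we have $[a,{}^rb]=1$. If $r$ and $r'$ agree in $Q$, we also have ${}^ra={}^{r'}a$.
3. For $a\in X$ and $L\in\mathcal L$, the element $a$ equals a fixed product of elements ${}^{\tilde s}b^{\pm1}$ with $s\in L$ and $b\in X$.

Call a word $w$ *good* if $X$ and ${}^wX$ commute elementwise in $\tilde G$. Goodness is preserved by inversion and by free cancellation.

**Lemma.**

(a) *Suppose that $w=w_1\alpha w_2$ and $w'=w_1\alpha'w_2$ differ by a swap, and that $w_1$ or $w_2$ is good. Then $w$ is good if and only if $w'$ is.*

(b) *Let $L\in\mathcal L$. Suppose that for each $s\in L$ there is a word $r_s$ such that $w_0r_s$ is good, and such that $r_s$ and $r\tilde s$ agree in $Q$ and have length at most $\ell$. Then $w_0r$ is good.*

*Proof.* We have $w'={}^{w_1}(\alpha'\alpha^{-1})\,w=w\cdot{}^{w_2^{-1}}(\alpha^{-1}\alpha')$. By (1), one of the two correcting factors centralizes $X$. This gives (a).

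In (b), the words $w_0r\tilde s$ are good by (2). By (3), ${}^{w_0r}X$ lies in the subgroup generated by the sets ${}^{w_0r\tilde s}X$. ∎

**4.3.** We can now prove that tameness is sufficient.

**Proposition.** *Every extension $G$ of a tame module $A$ by $Q$ is finitely presented.*

*Proof.* We show that all words are good if $\ell$ is large. Below, "bounded" means bounded in terms of the data chosen before $\ell$, and we take $\ell$ larger than all the resulting bounds on lengths.

Call a word *monotone* if it contains no letter together with its inverse. Call it *admissible* if this holds for the horizontal letters. If $w=w_1\alpha w_2$ is admissible, then the vectors $a,a_1,a_2$ of horizontal exponent sums of $w,w_1,w_2$ satisfy

$$|a_1|^2+|a_2|^2\le|a|^2.\tag{4.3}$$

If $w$ is monotone, the same holds for the vertical exponent sums. For an integer vector $a$ and an integer $C>0$, let $a^{[C]}$ have coordinates $\operatorname{sgn}(a_i)\max(|a_i|-C,0)$.

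*Step 1: monotone words representing elements $q\in\Omega$ are good.* The sublevel sets of $F$ are finite, so we may induct on $F(q)$. Let $w$ be such a word and $b$ its vector of vertical exponent sums. The differences $t(q)-b$ and $F(q)-|b|$ are bounded. If $|t(q)|$ is at most a fixed bound $T'\ge T$, then $w$ has bounded length and is good by relation (2). So assume $|t(q)|>T'$.

Consider the rearrangements of $w$ which keep the horizontal letters in their order. They are connected by swaps of the first kind. At each swap, $w_1$ and $w_2$ are monotone and represent elements of $\Omega$. By (4.3), one of them has a vertical exponent vector of length at most $|b|/\sqrt2$. If $T'$ is large enough, this word has a smaller value of $F$ and so is good. By Lemma 4.2(a), it suffices to find one good rearrangement.

Inverting $w$ if necessary, we obtain from Lemma 4.1 a rule $L$ with $qs\in\Omega$ and $F(qs)<F(q)$ for $s\in L$. Choose a monotone word for each $qs$. Its vertical exponents differ from those of $w$ by at most a constant $C$.

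Let $w_0$ be a monotone vertical word with exponent vector $b^{[C]}$. Then $w$ can be rearranged as $w_0r$, and the word for $qs$ as $w_0r_s$, with $r$ and $r_s$ of bounded length. The words $w_0r_s$ are good by induction. Hence $w_0r$ is good by Lemma 4.2(b).

*Step 2: admissible words representing elements of $\Omega$ are good.* Induct on the length. If the word is not monotone, move some vertical letter next to its inverse by swaps and cancel the pair. At each swap the prefix $w_1$ is shorter, is admissible, and represents an element of $\Omega$. So it is good, and Lemma 4.2(a) applies.

*Step 3: all admissible words are good.* Induct on $|\bar q|^2$, where $q$ is the element represented. By Step 2 we may assume $|\bar q|>R$.

Any two admissible words representing $q$ are connected, through admissible words, by swaps and by insertions and cancellations of inverse pairs of vertical letters. At each swap, $w_1$ or $w_2$ is good by (4.3) and induction. So it suffices to find one good admissible word for $q$.

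Replacing $q$ by $q^{-1}$ if necessary, we obtain from (3.3) a rule $L\in\mathcal L_0$ with $|\bar q+\bar s|<|\bar q|$ for $s\in L$. Fix an integer $C\ge\ell_0$. Represent $q$ by an admissible word $w_0r$, where $w_0$ has horizontal exponent vector $\bar q^{[C]}$ and $r$ is horizontal of bounded length.

Let $r_s$ be a monotone word which agrees with $r\tilde s$ in $Q$. It has bounded length, and $w_0r_s$ is an admissible word for $qs$. It is good by induction, so $w_0r$ is good by Lemma 4.2(b).

*Step 4: all words are good.* Induct on the number of horizontal letters. If the word is not admissible, move some horizontal letter next to its inverse by swaps and cancel the pair. At each swap the prefix $w_1$ has fewer horizontal letters, so Lemma 4.2(a) applies.

It follows that the sets ${}^wX$ generate an abelian normal subgroup of $\tilde G$. By relations (1), the quotient is nilpotent. Thus $\tilde G$ satisfies the maximal condition on normal subgroups. The kernel of the epimorphism $\tilde G\to G$ is therefore normally generated by a finite set. ∎

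**4.4.** From now on $G$ is a finitely generated group, $A$ is an abelian normal $p$-subgroup, and $Q=G/A$ is polycyclic-by-finite. Then $A$ is a finitely generated module, so $p^eA=0$ for some $e$. Put $\bar Q=Q/C_Q(A)$.

**Lemma.**

(a) *If a subgroup of $Q$ acts nilpotently on the quotient of $A$ by a finite submodule, then its image in $\bar Q$ is finite.*

(b) *There is a polycyclic-by-finite normal subgroup $D$ of $G$ such that $G/D$ is an extension of an abelian $p$-group $A'$ by $\bar Q$. The quotient map induces a module homomorphism $A\to A'$ with finite kernel and cokernel.*

*Proof.* (a) A subgroup of finite index acts nilpotently on $A$ itself. A unipotent automorphism of a group of exponent $p^e$ has finite order, and periodic polycyclic-by-finite groups are finite.

(b) Let $H=C_G(A)$, and write $H=AH_0$ with $H_0$ finitely generated. The central subgroup $H_0\cap A$ has a finitely presented quotient in $H_0$, so it is finitely generated. Thus $H_0$ is polycyclic-by-finite.

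Let $D$ be generated by the commutators and the $p^e$-th powers in $H$. It is normal in $G$. It lies in $H_0$, because $A$ is central in $H$ and is killed by $p^e$. Put $A'=H/D$. The kernel $A\cap D$ and the cokernel $H/AD$ are finitely generated abelian torsion groups. ∎

**4.5.** We need two published results.

- [BRW]: every finitely presented abelian-by-polycyclic group is virtually nilpotent-by-nilpotent.
- [Br]: every finitely presented abelian-by-nilpotent group is virtually an extension of a nilpotent group by a nilpotent group of class at most two.

They enter only in the implication (a)$\Rightarrow$(b) of our main result.

**Theorem.** *Let $G$ be a finitely generated group and $A$ an abelian normal $p$-subgroup such that $Q=G/A$ is polycyclic-by-finite. Put $M=A/pA$ and $\bar Q=Q/C_Q(A)$. The following are equivalent.*

(a) *$G$ is finitely presented.*

(b) *$\bar Q$ is virtually nilpotent of class at most two, and $G$ is of type $FP_2$ over $\mathbb F_p$.*

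(c) *$\bar Q$ is virtually nilpotent of class at most two, and $\bigwedge^2M$ is a finitely generated $\mathbb F_pQ$-module.*

(d) *$\bar Q$ is virtually nilpotent of class at most two, and $M\otimes M$ is a finitely generated $\mathbb F_pQ$-module.*

(e) *$\bar Q$ has a torsion-free subgroup of finite index, nilpotent of class at most two, over which $A$ is tame.*

*Proof.* Finite presentability is unaffected by passing to a subgroup of finite index. It is also unaffected by factoring out a polycyclic-by-finite normal subgroup.

(a)$\Rightarrow$(b). Only the assertion on $\bar Q$ needs proof. By [BRW], $G$ has a normal subgroup $G_1$ of finite index such that some term $\gamma_r(G_1)$ of its lower central series is nilpotent. By Fitting's theorem $A\gamma_r(G_1)$ is nilpotent, so $\gamma_r(G_1)$ acts nilpotently on $A$. By Lemma 4.4(a) it has finite image in $\bar Q$. Since $\bar Q$ is virtually torsion-free, it is virtually nilpotent.

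We may thus assume that $\bar Q$ is nilpotent. Then the group $G/D$ of Lemma 4.4(b) is finitely presented and abelian-by-nilpotent. By [Br], it has a normal subgroup $G_2/D$ of finite index with $\gamma_3(G_2/D)$ nilpotent. As before, $\gamma_3(G_2)$ acts nilpotently on $A/(A\cap D)$, so it has finite image in $\bar Q$. Hence $\bar Q$ is virtually of class at most two.

(b)$\Rightarrow$(c) is Lemma 2.2.

(c)$\Rightarrow$(e). Let $Q_1\subset\bar Q$ be torsion-free, of finite index and of class at most two. The modules $M$ and $\bigwedge^2M$ remain finitely generated over $Q_1$. By Proposition 3.4, $M$ is tame. By Lemma 3.2(c), so is $A$.

(e)$\Rightarrow$(a). Replacing $G$ by the preimage of the given subgroup, we may assume that $\bar Q$ is as in §3.1 and that $A$ is tame. By Lemma 3.2(b) and (c), the module $A'$ of Lemma 4.4(b) is tame. By Proposition 4.3, $G/D$ is finitely presented, and hence so is $G$.

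(e)$\Rightarrow$(d). Let $Q_1$ be the given subgroup. By Lemma 3.2, $M\oplus M$ is tame, so $(M\oplus M)\rtimes Q_1$ is finitely presented. By Lemma 2.2, $\bigwedge^2(M\oplus M)$ is finitely generated, and $M\otimes M$ is a direct summand of it.

(d)$\Rightarrow$(c) is obvious. ∎

**4.6.** The theorem shows that finite presentability of $G$ depends only on the $Q$-module $A/pA$. More generally, we have the following.

**Corollary.** *Suppose that $G$ is finitely presented. Let $A''$ be a $\mathbb ZQ$-module with a finite filtration whose factors are subquotients of $A/pA$. Then every extension of $A''$ by $Q$ is finitely presented.*

*Proof.* The group $C_Q(A)$ acts nilpotently on $A''$, hence through a finite group. So $Q/C_Q(A'')$ is virtually nilpotent of class at most two. The tensor square of $A''/pA''$ has a finite filtration by subquotients of the noetherian module $M\otimes M$. Now apply Theorem 4.5(d). ∎

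## 5. Examples

**5.1.** We begin with a group of the type found in [RS]. Let $H=\langle x,y,z\rangle$ be the Heisenberg group, with $xyx^{-1}=zy$, and let $Q=H\times\langle c\rangle$. Let $z$, $y$ and $c$ act on the field $k(\zeta,\theta)$ as multiplication by $\zeta$, $\theta$ and $1+\zeta$. Let $x$ act by $f(\theta)\mapsto(1+\theta)f(\zeta\theta)$. The submodule $A$ generated by $a=1$ satisfies

$$xa=a+ya,\qquad ca=a+za.$$

Among three real numbers which are not all equal, the least or the greatest occurs only once. Let $\xi\ne0$.

- If $\xi$ is non-zero on the centre $\langle z,c\rangle$, apply this remark to its values at $1,z,c$. The second relation then gives a rule in the centre on which $\xi$ or $-\xi$ is positive.
- Otherwise $\xi$ is a character, and we use $1,x,y$ and the first relation.

In both cases, iterating the rule shows that one of $\pm\xi$ lies in $\Sigma_A$. Thus $A$ is tame, and every extension of $A$ by $Q$ is finitely presented.

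**5.2.** Characters alone do not suffice. Let $A$ now be the $kH$-module generated by the same element $a$. The first relation still shows that one of $\pm u$ lies in $\Sigma_A$ for each non-zero character $u$.

Let $\xi(q)=\pm t(q)$. Let $\nu$ be the Gauss valuation of $k(\zeta,\theta)$ with $\nu(\zeta)=\pm1$ and $\nu(\theta)=0$. The element $z^ky^nx^ma$ is the product of $\zeta^k\theta^n$ and $|m|$ factors $(1+\zeta^j\theta)^{\pm1}$ with $|j|\le|m|$. Hence

$$\nu(qa)\ge\xi(q)-C|\bar q|^2$$

for a constant $C$. For large $\lambda$ it follows that $\nu\ge1$ on $A_{\Pi_\xi(\lambda,1)}$, so this subspace does not contain $a$. As this holds for both signs, $A$ is not tame. By Proposition 3.4 and Lemma 2.2, no extension of $A$ by $H$ is of type $FP_2$.

**5.3.** The exterior square criterion has no literal analogue over $\mathbb Z$. If $\mathbb Z$ acts on $A=\mathbb Z[1/6]$ as multiplication by $2/3$, then $\bigwedge^2A=0$, but $A\rtimes\mathbb Z$ is not finitely presented [BS].

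Tameness remains a candidate for the general criterion. Let $Q$ be as in §3.1 and let $A$ be arbitrary. By Proposition 4.3, tameness of $A$ is sufficient. Conversely, if an extension of $A$ by $Q$ is finitely presented, then $A/pA$ is tame for every prime $p$, by Lemma 2.2 and Proposition 3.4. We have not proved that $A$ itself must be tame. Step 5 in the proof of Proposition 3.4 multiplies two linear forms, and this requires both to take values in the same field.
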